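# De Giorgi–Nash Estimates for Space-Time Finite Elements: Schemes Without a Maximum Principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniform maximum-norm and Hölder bounds for finite element solutions of parabolic equations whose coefficients are only bounded and measurable in space and time. The method uses Lagrange elements of any degree in space and discontinuous Galerkin time stepping, on Lipschitz polytopes in any dimension. The meshes satisfy no acuteness condition, may be mildly graded, and may be replaced between time slabs. Every Hölder exponent below that of the continuous theory is attained. The proof localizes an energy estimate that controls the time derivative in a scaled $L^2$-norm, and uses it to show that limits of discrete solutions solve a uniformly parabolic equation. The corresponding elliptic estimate is obtained along the way. Two counterexamples in dimension three and higher mark the limits of the theory. Boundedness can fail on general shape-regular meshes, and it can fail for long higher-order time steps with exact integration in time.

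## 1 Introduction

**Issue – Pointwise bounds for rough coefficients:** By the theorems of De Giorgi [1] and Nash [2], solutions of $\dot u=\nabla\cdot(A\nabla u)$ are Hölder continuous whenever $A$ is bounded, measurable and uniformly elliptic. Much of the theory of nonlinear and coupled problems rests on this fact, because $A$ may depend on unknowns about which nothing has yet been proved. One would like the same bounds for finite element solutions, uniformly in the discretization.

The classical proofs rely on truncation or positivity, and Galerkin methods respect neither. The maximum principle fails for linear elements on general meshes [3] and for quadratic elements on all but very special meshes [4]. Unconditional positivity also restricts the usual time-stepping methods to first order [5].

**Remedy – Passing to the limit first:** A sequence of discrete solutions on finer and finer meshes can have a limit with more structure than any of its members. We show that such a limit solves a scalar uniformly parabolic equation, even if the coefficients oscillate on the scale of the mesh. Only quadratic energy identities are needed for this. The continuous theorem applies to the limit, and its conclusion transfers to the discrete solution on every scale that the discretization resolves.

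**Literary background:** Aguilera and Caffarelli [6] obtained discrete Hölder estimates for linear elements under acuteness assumptions. The work closest to ours is by Diening, Scharle and Süli [7]. They treat the elliptic problem with bounded measurable $A$, for linear elements on shape-regular meshes that are nonobtuse with respect to $A$. Parabolic versions are known for monotone difference schemes [8] and for random walks on graphs [9]. All these results use a sign condition on the discrete operator. For the elliptic problem in two dimensions on quasi-uniform meshes, the discrete Meyers estimate [10, Section 8.6] avoids such a condition. It does not give continuity in higher dimensions.

A separate line of work proves maximum-norm stability without a sign condition, by comparing discrete and continuous Green's functions. For semidiscrete parabolic problems on quasi-uniform meshes this has been done for smooth coefficients [11], for $W^{1,d+\epsilon}$ coefficients on convex polyhedra [12], and for the heat equation on nonconvex polyhedra [13]. Pointwise estimates for discontinuous Galerkin time stepping of the heat equation are given in [14, 15]. Such comparisons use approximation rates that are not available for merely measurable coefficients.

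**This work:** We address whether the De Giorgi–Nash estimates hold for standard Galerkin methods that have no maximum principle. Theorem 5.2 shows that they do. For the equation $\dot u=\nabla\cdot(A\nabla u+F)$ it gives

$$\|u_h\|_{L^\infty(\Omega\times(0,T))}\le C\big(\|u_0\|_{L^\infty(\Omega)}+\|F\|_{L^s(0,T;L^r(\Omega))}\big),\qquad \frac2s+\frac dr<1,$$

with no logarithmic factor, together with Hölder bounds up to the boundary. On a fixed quasi-uniform mesh this covers the semidiscrete method, and the implicit Euler method with any constant step. Theorem 5.1 is the elliptic counterpart. On mildly graded meshes it removes both the angle condition and the restriction to linear elements from [7]. To our knowledge the parabolic result is new in every dimension $d\ge2$, and the elliptic one for $d\ge3$.

Two of our hypotheses might look technical. The meshes must be mildly graded, in a sense close to that of [16]. Also, long higher-order steps require either collocation in time or a coefficient that varies little during the step. Theorems 7.1 and 7.2 show that neither hypothesis can be dropped. In particular, the theorem of [7] becomes false if its angle condition is simply deleted.

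**Analytic novelty:** Our starting point is the perturbed coercivity of Larson, Logg and Lundholm [17], whose core also appears in Cangiani, Dong and Georgoulis [18]. They test with $v+\delta k\dot v$, where $k$ is the time step, and so control $k^{1/2}\dot v$ in $L^2$ without a discrete Laplacian or a discrete $H^{-1}$-norm. The resulting norm is the integral of a density, so it can be localized. The analysis has four steps.

0. *Localization.* We combine the perturbed coercivity with the superapproximation of Nitsche and Schatz [19]. The scaled time derivative controls the errors caused by cutoff functions.
1. *Identification of limits.* A compensated compactness argument in the spirit of Murat and Tartar [20] shows that limits of discrete solutions solve an equation with the same ellipticity constants.
2. *Scales above $\sqrt k$.* The compactness method of Avellaneda and Lin [21] gives decay of the local energy.
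3. *Scales below $\sqrt k$.* A single time step is treated as an elliptic problem. Such a division into two regimes is familiar from Rothe's method [22].

**Paper overview:** Sections 2 and 3 describe the equation and its discretization. Section 4 contains the local energy estimates and the decay lemma. The main theorems are proved in Section 5, and Section 6 deduces uniform convergence. Section 7 gives the counterexamples. The appendices state the classical results we use and prove three elementary lemmas.

## 2 Problem

Let $d\ge2$, and let $\Omega\subset\mathbb R^d$ be a bounded polytope with Lipschitz boundary. An *epigraph* is a rotated copy of a set $\{x_d>\gamma(x_1,\dots,x_{d-1})\}$, where $\gamma$ is $L$-Lipschitz on $\mathbb R^{d-1}$. We fix $L$ and $r_0>0$ so that every ball $B$ of radius at most $r_0$ satisfies $\Omega\cap B=\mathcal O\cap B$ for some epigraph $\mathcal O$.

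For $0<\lambda\le\Lambda$, let $\mathbb M$ be the convex set of real $d\times d$ matrices $A$, not necessarily symmetric, with

$$A\xi\cdot\xi\ge\max\{\lambda|\xi|^2,\ \Lambda^{-1}|A\xi|^2\}\qquad\forall\xi\in\mathbb R^d.\tag{2.1}$$

Given a measurable $A:\Omega\times(0,T)\to\mathbb M$, we consider

$$\begin{cases}\dot u-\nabla\cdot(A\nabla u+F)=0&\text{in }\Omega\times(0,T],\\ u=0&\text{on }\partial\Omega\times(0,T],\\ u=u_0&\text{in }\Omega\times\{0\}.\end{cases}\tag{2.2}$$

Here $u_0$ is a bounded Borel function, and

$$\|F\|_{s,r}:=\|F\|_{L^s(0,T;L^r(\Omega))}<\infty,\qquad \beta:=1-\frac2s-\frac dr>0.\tag{2.3}$$

A source $f\in L^s(0,T;L^{\tilde r}(\Omega))$ with $1<\tilde r<d$ and $2/s+d/\tilde r<2$ can be put in this form by means of its Newtonian potential.

Solutions and data are extended by zero outside $\Omega$. With this convention we set

$$\omega(\rho):=\sup\{|u_0(x)-u_0(y)|:\ x,y\in\mathbb R^d,\ |x-y|\le\rho\}.$$

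Then $\omega\le2\sup|u_0|$, and $\omega(m\rho)\le m\,\omega(\rho)$ for $m\in\mathbb N$.

Let $\alpha_0$ be any exponent for which the continuous De Giorgi–Nash theorem, Theorem A.1, holds. We fix

$$0<\alpha<\alpha_0,\qquad\alpha\le\beta.\tag{2.4}$$

## 3 Method

### 3.1 Preliminaries

Let $0=t_0<\dots<t_N=T$. We call $I_n=(t_{n-1},t_n]$ a *slab* and write $k_n=|I_n|$. Each slab has its own conforming simplicial mesh $\mathcal T_n$ of $\Omega$, whose closed elements $K$ have diameter $h_K$. No relation between the meshes is required. For constants $C_0,\nu\ge1$ and $\mu\in[0,1]$ we assume the following.

* **(H1)** Every $K\in\mathcal T_n$ contains a ball of radius $h_K/C_0$, and $h_K^2\le C_0k_n$.
* **(H2)** $h_{K'}\le\nu h_K+\mu\operatorname{dist}(K,K')$ for all $K,K'\in\mathcal T_n$.
* **(H3)** $k_n\le\nu k_{n-1}$ for $n\ge2$, and $k_m\le\nu k_n+\mu(t_n-t_m)$ for $m\le n$.

Only $\mu$ will have to be small. Quasi-uniform meshes satisfy (H2) with $\mu=0$. Quasi-uniform slab lengths, and nondecreasing ones with bounded ratios, satisfy (H3) with $\mu=0$.

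A slab is called *short* if $k_n\le C_0h_K^2$ for all $K\in\mathcal T_n$. A short slab may be divided into finitely many time steps in an arbitrary way. Every other slab is a single time step. Arbitrarily small time steps are therefore allowed on quasi-uniform meshes.

### 3.2 Finite element spaces

Fix $p\ge1$ and $q\ge0$. Let $V_n\subset H^1_0(\Omega)$ be the Lagrange space of degree $p$ on $\mathcal T_n$, and let $\pi_n$ denote Lagrange interpolation. Let $W_n$ consist of the functions on $I_n$ that are polynomials of degree at most $q$ on each time step. We set $V_h^n=W_n\otimes V_n$.

We write $v_\tau^\pm$ for one-sided limits at time $\tau$, and put $[v]_\tau=v_\tau^+-v_\tau^-$ and $v_n^\pm=v_{t_n}^\pm$. The derivative $\dot v$ is taken step by step, and $(\cdot,\cdot)$ is the spatial $L^2$ inner product.

### 3.3 Finite element formulation

Put $u_{h,0}^-=u_0$. For $n=1,\dots,N$, the restriction of $u_h$ to $I_n$ is the element of $V_h^n$ that satisfies

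$$\int_{I_n}(\dot u_h,v)+(\mathcal A_n\nabla u_h+F,\nabla v)\,dt+\sum_\tau([u_h]_\tau,v_\tau^+)=0\qquad\forall v\in V_h^n.\tag{3.1}$$

The sum runs over the left endpoints of the steps in $I_n$. The coefficient enters through linear maps $\mathcal A_n(x):W_n^d\to W_n^d$, measurable in $x$, such that

$$\int_{I_n}\mathcal A_n\xi\cdot\xi\,dt\ge\max\Big\{\lambda\int_{I_n}|\xi|^2dt,\ \frac1\Lambda\int_{I_n}|\mathcal A_n\xi|^2dt\Big\}\qquad\forall\xi\in W_n^d.\tag{3.2}$$

The problem (3.1) is coercive and thus uniquely solvable. We have two choices of $\mathcal A_n$ in mind.

* *Exact integration.* Here $\mathcal A_n\xi$ is the $L^2(I_n)$-projection of $A\xi$ onto $W_n^d$. This is the standard cG($p$)dG($q$) method.
* *Collocation.* On each step, $\mathcal A_n\xi$ interpolates $A\xi$ at the $q+1$ right Radau points, assuming that $A$ is defined there. This is the Radau IIA method.

Both satisfy (3.2). For the second one, note that the Lagrange polynomials of the Radau points are mutually orthogonal.

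On a slab with a single step, we call $\mathcal A_n$ *diagonal* if there are an orthogonal basis $\ell_0,\dots,\ell_q$ of $W_n$ and measurable $A_i:\Omega\to\mathbb M$ such that $\mathcal A_n(x)(\ell_i\xi)=\ell_iA_i(x)\xi$ for $\xi\in\mathbb R^d$. Our last hypothesis is the following.

* **(H4)** On every slab that is not short, $\mathcal A_n$ differs from a diagonal map by at most $\mu$ in operator norm, uniformly in $x$.

Collocation is always diagonal. Exact integration is diagonal if $q=0$ or if $A$ is independent of time. It satisfies (H4) whenever $|A(x,t)-A(x,t')|\le\mu$ for $t,t'$ in the same slab.

## 4 Analytic preliminaries

In Sections 4 and 5 we write $u$ for $u_h$, and $\|\cdot\|_X$ is the norm of $L^2(X)$. In this section, constants depend only on $d,p,q,\lambda,\Lambda,L,C_0$ and the exponents $\alpha,\alpha_0$. Only (H1) and $F\in L^2$ are used.

### 4.1 The energy density

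Let $u_{n-1}^\circ$ be the $L^2$-projection of $u_{n-1}^-$ onto $V_n$, and let $j_n=u_{n-1}^\circ-u_{n-1}^-$. We write $[u]_\tau^\circ$ for the jumps in (3.1) with $u_{n-1}^-$ replaced by $u_{n-1}^\circ$. The discrete time derivative $D_tu\in V_h^n$ is defined, for each $x$, by

$$\int_{I_n}D_tu\,\phi\,dt=\int_{I_n}\dot u\,\phi\,dt+\sum_\tau[u]_\tau^\circ\,\phi_\tau^+\qquad\forall\phi\in W_n.\tag{4.1}$$

With the flux $\sigma=\mathcal A_n\nabla u+F$, the scheme reads

$$j_n\perp V_n,\qquad\int_{I_n}(D_tu,v)+(\sigma,\nabla v)\,dt=0\quad\forall v\in V_h^n.\tag{4.2}$$

Consider a step $J$ with left endpoint $\tau$. The map $(\dot u,[u]_\tau^\circ)\mapsto D_tu|_J$ is injective, as one sees by first taking $\phi$ to be the Legendre polynomial of degree $q$. By scaling, for each $x$,

$$|J|\int_J|D_tu|^2dt\simeq|J|\int_J|\dot u|^2dt+|[u]_\tau^\circ|^2.\tag{4.3}$$

On $I_n$ we define the nonnegative functions $g$ and $G$ by

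$$g^2=|\nabla u|^2+k_n|D_tu|^2+k_n^{-1}j_n^2,\qquad G^2=g^2+|F|^2.\tag{4.4}$$

The integral of $g^2$ corresponds to the square of the $X$-norm in [17]. Let $\bar u=u_n^-$ on $I_n$. We sum the variation of $u$ over the steps and use (4.3) and the Cauchy–Schwarz inequality. For each $x$ this gives

$$\sup_{t\in I_n}\big(|u-u_{n-1}^\circ|^2+|u-u_{n-1}^-|^2+|u-\bar u|^2\big)\lesssim\int_{I_n}g^2dt.\tag{4.5}$$

### 4.2 Local estimates on a slab

For $\psi\in C_c^2(\mathbb R^d)$, let $S$ be the union of the elements of $\mathcal T_n$ that meet $\operatorname{supp}\psi$. In this subsection $\|\cdot\|$ is the norm of $L^2(S\times I_n)$. The inequality $h_K^2\le C_0k_n$ is needed only for $K\subset S$.

**Lemma 4.1 (Local consistency).** *If $\psi$ vanishes outside $\Omega$, then*

$$\Big|(u_n^--u_{n-1}^-,\psi)+\int_{I_n}(\sigma,\nabla\psi)\,dt\Big|\lesssim k_n^{1/2}\|\nabla^2\psi\|_{L^\infty}|S\times I_n|^{1/2}\|G\|.$$

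*Proof.* By (3.1), the left-hand side is unchanged if $\psi$ is replaced by $z=\psi-\pi_n\psi$. By (H1) we have $|z|\lesssim k_n\|\nabla^2\psi\|_{L^\infty}$ and $|\nabla z|\lesssim k_n^{1/2}\|\nabla^2\psi\|_{L^\infty}$. It remains to note that $\|u_n^--u_{n-1}^-\|_S\lesssim\|g\|$ by (4.5), and $\|\sigma\|\lesssim\|G\|$ by (3.2). ∎

**Lemma 4.2 (Localized perturbed coercivity).** *Let $\rho^2\ge C_0k_n$ and $\varepsilon=k_n^{1/2}/\rho$. Suppose that $\psi\ge0$ and $\rho|\nabla\psi|+\rho^2|\nabla^2\psi|\lesssim1$. Let $w=u-c$ with $c\in\mathbb R$, where either $c=0$ or $\psi$ vanishes outside $\Omega$. Put*

$$\mathcal R=\varepsilon\big(\|G\|^2+\rho^{-2}\|w\|^2\big),\qquad J_n=j_n^2+\sum_\tau|[u]_\tau^\circ|^2.$$

*Then*

$$\tfrac12\big(\psi,|w_n^-|^2-|w_{n-1}^-|^2+J_n\big)+\int_{I_n}(\psi\sigma,\nabla u)+(w\sigma,\nabla\psi)\,dt\le C\mathcal R.\tag{4.6}$$

*Suppose also that $\psi=\eta^2$, where $\eta$ is a standard cutoff that equals one on a ball $B_\rho$ and is supported in $B_{2\rho}$. Then, for a constant $c_1>0$,*

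$$\big(\eta^2,|w_n^-|^2-|w_{n-1}^-|^2\big)+c_1\int_{I_n}(\eta^2,g^2)\,dt\le C\int_{I_n}\!\int_{B_{3\rho}}\big(\rho^{-2}w^2+|F|^2+\varepsilon g^2\big).\tag{4.7}$$

*Proof.* Let $h$ denote the local mesh size. If $v=w$ or $v\in V_h^n$, then $\pi_n(\psi v)\in V_h^n$. We use this test function in (4.2). Lemma B.1 and $h\lesssim k_n^{1/2}$ give

$$\Big|\int_{I_n}(D_tu,\psi v)+(\sigma,\nabla(\psi v))\,dt\Big|\lesssim\rho^{-1}\|G\|\big(\|h\nabla v\|+\varepsilon\|v\|\big).\tag{4.8}$$

For $v=w$ the right-hand side is at most $C\mathcal R$.

Let $w^\circ=u_{n-1}^\circ-c$. Since $j_n\perp\pi_n(\psi w^\circ)$, Lemma B.1 also gives

$$|(j_n,\psi w^\circ)|\lesssim\varepsilon\|j_n\|_S\big(\|h\nabla w^\circ\|_S+\varepsilon\|w^\circ\|_S\big).$$

Compare $w^\circ$ with the mean of $w$ over $I_n$. By (4.5) and a spatial inverse estimate,

$$\|h\nabla w^\circ\|_S\lesssim\|g\|,\qquad\|w^\circ\|_S\lesssim k_n^{-1/2}\|w\|+\|g\|.$$

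As $\|j_n\|_S\le\|g\|$, we get $|(j_n,\psi w^\circ)|\lesssim\mathcal R$. Now (4.6) follows from the pointwise identity

$$2j_nw^\circ+2\int_{I_n}D_tu\,w\,dt=|w_n^-|^2-|w_{n-1}^-|^2+J_n.$$

We next show that

$$\int_{I_n}(\psi,k_n|D_tu|^2)\,dt\lesssim\int_{I_n}(\psi,|\nabla u|^2+|F|^2)\,dt+(\psi,J_n)+\mathcal R.\tag{4.9}$$

Take $v=k_n\dot u$ if the slab is a single step, and $v=k_nD_tu$ otherwise. In both cases $\|h\nabla v\|\lesssim\|v\|\lesssim k_n^{1/2}\|g\|$. Hence (4.8) yields

$$\int_{I_n}(\psi D_tu,v)+(\psi\sigma,\nabla v)\,dt\le C\mathcal R.$$

For a single step, (4.1) and temporal inverse estimates give, for each $x$,

$$\int_{I_n}D_tu\,v\,dt\ge\frac{k_n}2\int_{I_n}|\dot u|^2dt-CJ_n,\qquad\int_{I_n}|\nabla v|^2dt\lesssim\int_{I_n}|\nabla u|^2dt.$$

Together with (3.2) and (4.3), this proves (4.9).

A slab with several steps is short, so $\|\nabla v\|_K\lesssim k_n^{1/2}\|D_tu\|_K$ at each time. With $\psi_K=\max_K\psi$ we obtain

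$$\Big|\int_{K\times I_n}\psi\,\sigma\cdot\nabla v\Big|\le\tfrac12\psi_Kk_n\|D_tu\|_{K\times I_n}^2+C\psi_K\|\sigma\|_{K\times I_n}^2.$$

Since $\psi_K\le\psi+C\varepsilon$ on $K$, (4.9) follows in this case too.

Finally, let $\psi=\eta^2$. By (3.2) and Young's inequality, the time integral in (4.6) is at least

$$\frac\lambda2\int_{I_n}(\eta^2,|\nabla u|^2)\,dt-C\big(\rho^{-2}\|w\|^2+\|F\|^2\big).$$

We add a small multiple of (4.9) to (4.6) and use $S\subset\overline{B_{3\rho}}$. This gives (4.7). ∎

### 4.3 Decay of the energy

For $x\in\mathbb R^d$ we set

$$Q_\rho(x,n)=B_\rho(x)\times\big(\max\{0,t_n-\rho^2\},\,t_n\big],\qquad e(\rho)=\rho^{-d/2}\|g\|_{Q_\rho(x,n)}.$$

We shall use summation by parts in the following form. If $\bar a=a_m$ on $I_m$, and $\chi$ is Lipschitz with $\chi(t_0)=0$, then

$$\sum_{m\le n}\chi(t_{m-1})(a_m-a_{m-1})=\chi(t_n)a_n-\int_{t_0}^{t_n}\bar a\,\dot\chi\,dt.\tag{4.10}$$

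**Lemma 4.3 (Decay on resolved cylinders).** *There are $\theta,\varepsilon_0\in(0,1)$ and $C_1\ge1$ with the following property. Let $\rho\le\min\{r_0,\sqrt{t_n}\}$, and suppose that $k_m\le\varepsilon_0^2\rho^2$ for every slab that meets $(t_n-\rho^2,t_n]$. Then*

$$e(\theta\rho)\le\tfrac14\theta^\alpha e(\rho)+C_1\rho^{-d/2}\|F\|_{Q_\rho(x,n)}.\tag{4.11}$$

*The inequality $h_K^2\le C_0k_m$ is needed only for elements that meet $B_\rho(x)$.*

*Proof.* The number $\theta\le1/16$ is chosen at the end. Suppose that for every $i\ge2$ the claim fails with $\varepsilon_0=1/i$ and $C_1=i$. The statement is invariant under translations, rotations, parabolic scaling and multiplication by constants. We therefore have discrete solutions $u_i$ on domains $\Omega_i$ such that, with $Q_\rho=B_\rho(0)\times(-\rho^2,0]$,

$$\|g_i\|_{Q_1}=1,\qquad\|F_i\|_{Q_1}\to0,\qquad\theta^{-d/2}\|g_i\|_{Q_\theta}>\tfrac14\theta^\alpha.\tag{4.12}$$

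The time $0$ is the end of a slab. The sizes of all slabs and elements that meet $Q_1$ tend to zero. Inside $B_1$, each $\Omega_i$ agrees with an epigraph in the direction $x_d$. We write $B=B_{1/2}$ and $Q=Q_{1/2}$, and we pass to subsequences freely.

*Step 1: Compactness.* We may assume that one of two cases holds for all $i$.

* (a) $B\subset\Omega_i$. Let $\mathcal O$ be a half-space containing $B$.
* (b) $B\not\subset\Omega_i$. Then $|B_1\setminus\Omega_i|\gtrsim1$. The bounding graphs meet $B_1$ because $g_i\ne0$. They converge locally uniformly to the boundary of an epigraph $\mathcal O$.

In both cases, every compact subset of $\mathcal O\cap B$ lies in $\Omega_i$ for large $i$. Let $\psi\in C_c^\infty(\mathcal O\cap B)$. Summing Lemma 4.1 over the slabs shows that $t\mapsto(\bar u_i(t),\psi)$ has uniformly bounded variation on $(-\frac14,0]$. Moreover, $\|u_i-\bar u_i\|_Q\to0$ by (4.5).

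In case (a), fix $\psi_0\in C_c^\infty(B)$ with integral one and put $c_i=(\bar u_i(0),\psi_0)$. In case (b), put $c_i=0$. Then $w_i=u_i-c_i$ satisfies $\|w_i\|_Q\lesssim1$. In case (a) this follows from the variation bound and Poincaré's inequality. In case (b) it follows from Friedrichs' inequality on $B_1$.

By Helly's theorem, $(w_i,\psi)$ is precompact in $L^2(-\frac14,0)$ for each $\psi\in C_c^\infty(\mathcal O\cap B)$. For $\psi\in C_c^\infty(B\setminus\overline{\mathcal O})$ it vanishes for large $i$. Lemma A.1 therefore gives

$$w_i,\bar w_i\to w,\qquad\nabla w_i\rightharpoonup\nabla w,\qquad\sigma_i\rightharpoonup\sigma\qquad\text{in }L^2(Q).$$

The limit $w$ vanishes outside $\mathcal O$, and $\|w\|_Q\lesssim1$.

*Step 2: The limit equation.* Let $\psi\in C_c^\infty((\mathcal O\cap B)\times(-\frac14,0))$. On each slab $I_m$ we apply Lemma 4.1 to $\psi(\cdot,t_{m-1})$, and we sum by (4.10). The total error is $O(\max k_m^{1/2})$. In the limit,

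$$\int_Q(-w\dot\psi+\sigma\cdot\nabla\psi)=0.\tag{4.13}$$

Thus $\dot w=\nabla\cdot\sigma$ in $(\mathcal O\cap B)\times(-\frac14,0)$. Since $\nabla w,\sigma\in L^2$, mollification gives

$$\int_Q\big(\tfrac12w^2\dot\psi-w\,\sigma\cdot\nabla\psi\big)=\int_Q\psi\,\sigma\cdot\nabla w.\tag{4.14}$$

*Step 3: Ellipticity of the limit.* Let in addition $\psi\ge0$. We sum (4.6) in the same way, with $\rho=1$, and drop the nonnegative terms $J_m$. The sum of the remainders tends to zero. The strong convergence of $w_i$ and $\bar w_i$, together with (4.14), gives

$$\limsup_{i\to\infty}\sum_m\int_{I_m}\big(\psi(\cdot,t_{m-1})\sigma_i,\nabla u_i\big)\,dt\le\int_Q\psi\,\sigma\cdot\nabla w.$$

The weight on the left is constant in time on each slab, so (3.2) applies. It converges uniformly to $\psi$, and $F_i\to0$. By weak lower semicontinuity,

$$\lambda\int_Q\psi|\nabla w|^2\le\int_Q\psi\,\sigma\cdot\nabla w,\qquad\frac1\Lambda\int_Q\psi|\sigma|^2\le\int_Q\psi\,\sigma\cdot\nabla w.$$

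Since $\psi$ is arbitrary, the corresponding inequalities hold almost everywhere. By Lemma A.2, $\sigma=A_\infty\nabla w$ for a measurable $A_\infty$ with values in $\mathbb M$. Theorem A.1, rescaled to $Q$, now gives

$$\operatorname*{ess\,osc}_{Q_{3\theta}}w\lesssim\theta^{\alpha_0}.$$

*Step 4: Return to the discrete energy.* If $B_{3\theta}\subset\mathcal O$, let $c$ be the mean of $w$ over $Q_{3\theta}$. Otherwise we are in case (b), the function $w$ vanishes on a subset of $Q_{3\theta}$ of positive measure, and we let $c=0$. Either way, $|w-c|\lesssim\theta^{\alpha_0}$ on $Q_{3\theta}$, and (4.7) applies to $w_i-c$ with $\rho=\theta$ for large $i$.

Let $\chi$ vanish for $t\le-4\theta^2$, equal one for $t\ge-2\theta^2$, and be affine in between. We multiply (4.7) on $I_m$ by $\chi(t_{m-1})$ and sum by (4.10). The terms $\varepsilon g_i^2$ disappear in the limit, so

$$\limsup_{i\to\infty}\|g_i\|_{Q_\theta}^2\lesssim\theta^{-2}\|w-c\|_{Q_{3\theta}}^2\lesssim\theta^{d+2\alpha_0}.$$

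The constants do not depend on $\theta$. As $\alpha<\alpha_0$, this contradicts (4.12) if $\theta$ was chosen small enough. ∎

From now on we assume that

$$\mu\le\mu_0:=\min\{\varepsilon_0^2/4,\ \theta^\alpha/(4C_1)\}.\tag{4.15}$$

The threshold $\mu_0$ does not depend on $\nu$.

## 5 Stability analysis

Constants may now also depend on $\nu,\Omega,T,r$ and $s$. We measure the data by

$$M_n=\omega(\sqrt{t_n})+t_n^{\beta/2}\|F\|_{s,r},\qquad\Phi_n(\rho)=M_n\Big(\frac\rho{\sqrt{t_n}}\Big)^\alpha.$$

Hölder's inequality gives

$$\rho^{-d/2}\|F\|_{Q_\rho(x,n)}\lesssim\rho^\beta\|F\|_{s,r}\le\Phi_n(\rho)\qquad\text{for }\rho\le\sqrt{t_n}.\tag{5.1}$$

### 5.1 Scales above the slab size

**Lemma 5.1 (A uniformly local energy estimate).** *Assume (H1). For every ball $B$ of radius $\sqrt{t_n}$,*

$$\int_0^{t_n}\!\int_B\big(t_n^{-1}|u-u_0|^2+G^2\big)\lesssim t_n^{d/2}M_n^2.$$

*Proof.* Let $\rho=\kappa\sqrt{t_n}$, with $\kappa\ge\sqrt{C_0}$ to be chosen. Define the finite quantities

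$$X=\sup_x\int_0^{t_n}\!\int_{B_\rho(x)}\big(t_n^{-1}|u-u_0|^2+g^2\big),\qquad\Theta=\rho^d\omega(\rho)^2+\sup_x\int_0^{t_n}\!\int_{B_\rho(x)}|F|^2.$$

Given $x$, let $c=u_0(x)$ if $B_{2\rho}(x)\subset\Omega$, and $c=0$ otherwise. In both cases $|u_0-c|\lesssim\omega(\rho)$ on $B_{3\rho}(x)$.

On each of the first $n$ slabs, (4.7) holds with $\varepsilon\le1/\kappa$. We sum over the slabs and cover $B_{3\rho}(x)$ by balls of radius $\rho$. This gives

$$\max_{m\le n}\|u_m^--u_0\|_{B_\rho(x)}^2+\int_0^{t_n}\!\int_{B_\rho(x)}g^2\lesssim\Theta+\kappa^{-1}X.$$

By (4.5), the left-hand side also controls $t_n^{-1}\int_0^{t_n}\int_{B_\rho(x)}|u-u_0|^2$. Hence $X\le C\Theta+C\kappa^{-1}X$, with $C$ independent of $\kappa$. We fix $\kappa\ge2C$ and estimate $\Theta$ by (5.1) and the subadditivity of $\omega$. ∎

Let $u_\rho(x,n)$ denote the mean of $u$ over $Q_\rho(x,n)$.

**Lemma 5.2 (Morrey and Campanato estimates).** *Assume (H1), (H3) and (4.15). For all $x$ and $n$,*

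$$\rho^{-d/2}\|G\|_{Q_\rho(x,n)}\lesssim\Phi_n(\rho)\qquad\text{if }\rho\ge\sqrt{k_n},\tag{5.2}$$

$$\rho^{-(d+2)/2}\|u-u_\rho(x,n)\|_{Q_\rho(x,n)}\lesssim\Phi_n(\rho)\qquad\text{if }\sqrt{k_n}\le\rho\le2\sqrt{t_n}.\tag{5.3}$$

*Proof.* Let $\rho_0=\min\{r_0,\sqrt{t_n}\}$, which is comparable to $\sqrt{t_n}$. For $\rho\ge\rho_0$, (5.2) follows from Lemma 5.1 by covering.

By (H3), every slab that meets $(t_n-\rho^2,t_n]$ satisfies

$$k_m\le\nu k_n+\mu\rho^2.\tag{5.4}$$

Lemma 4.3 thus applies when $2\nu k_n/\varepsilon_0^2\le\rho^2\le\rho_0^2$. In this range, (5.1) gives

$$e(\theta\rho)\le\tfrac14\theta^\alpha e(\rho)+C\Phi_n(\rho).$$

By induction, $e(\theta^j\rho_0)\lesssim\Phi_n(\theta^j\rho_0)$ down to a radius of at most $C\sqrt{k_n}$. The remaining radii are covered by the inequality $e(\rho)\le(\rho'/\rho)^{d/2}e(\rho')$ for $\rho\le\rho'$. This proves (5.2).

We turn to (5.3). If $B_\rho(x)\not\subset\Omega$, then $u$ vanishes on a fixed fraction of $B_{2\rho}(x)$. Friedrichs' inequality at each time and (5.2) give the claim.

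Otherwise, choose $\psi\in C_c^\infty(B_\rho(x))$ with integral one and $|\nabla^j\psi|\lesssim\rho^{-d-j}$ for $j\le2$. By (5.4) and (H1), the cells $K\times I_m$ that meet $Q_\rho(x,n)$ lie in $Q_{C\rho}(x,n)$. We write

$$u-(u_n^-,\psi)=\big(u-(u,\psi)\big)+(u-\bar u,\psi)+(\bar u-u_n^-,\psi).$$

The first two terms have $L^2(Q_\rho)$-norm at most $C\rho\|g\|_{Q_{C\rho}}$, by Poincaré's inequality and (4.5). The third is pointwise at most $C\rho^{-d/2}\|G\|_{Q_{C\rho}}$, by summing Lemma 4.1. Now apply (5.2). ∎

### 5.2 Scales below the slab size

In this subsection $\mathcal T$ is a single mesh that is shape regular with constant $C_0$ and satisfies (H2) with $\mu\le\mu_0$. Its Lagrange space is $V\subset H_0^1(\Omega)$.

**Lemma 5.3 (A Hölder estimate for nearly decoupled systems).** *Let $U=(U_0,\dots,U_q)\in V^{q+1}$ satisfy*

$$(A_i\nabla U_i+E_i+F_i,\nabla v)=(f_i,v)\qquad\forall v\in V,\quad i=0,\dots,q,$$

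*where $A_i:\Omega\to\mathbb M$ and $|E|\le\mu|\nabla U|$ pointwise. Let $0<R\le\sqrt T+\operatorname{diam}\Omega$, and put*

$$H=\sup_zR^{1-d/2}\|\nabla U\|_{B_R(z)}+\sum_i\big(R^{1-d/r}\|F_i\|_{L^r}+R^2\|f_i\|_{L^\infty}\big).$$

*Then $|U(x)-U(y)|\lesssim H(|x-y|/R)^\alpha$ whenever $|x-y|\le R$.*

*Proof.* Fix $z\in\mathbb R^d$, and put $\tilde e(\rho)=\rho^{1-d/2}\|\nabla U\|_{B_\rho(z)}$. We integrate $f_i$ in the first coordinate, starting from $z_1$. This writes $f_i=\nabla\cdot F_i'$ with $|F_i'|\le\rho\|f_i\|_{L^\infty}$ on $B_\rho(z)$.

Suppose that $\rho\le\min\{R,r_0\}$ and that all elements meeting $B_\rho(z)$ satisfy $h_K\le\varepsilon_0\rho$. Each $U_i$ is a time-independent solution of (3.1) with coefficient $A_i$, datum $E_i+F_i+F_i'$ and time step $\varepsilon_0^2\rho^2$. Its energy density is $g=|\nabla U_i|$. We apply Lemma 4.3 to each component. Since $\alpha\le1-d/r$, we obtain

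$$\tilde e(\theta\rho)\le\big(\tfrac14\theta^\alpha+C_1\mu\big)\tilde e(\rho)+CH(\rho/R)^\alpha\le\tfrac12\theta^\alpha\tilde e(\rho)+CH(\rho/R)^\alpha.$$

Iteration along the radii $\theta^j\min\{R,r_0\}$ gives

$$\tilde e(\rho)\lesssim H(\rho/R)^\alpha\tag{5.5}$$

for $\rho_*\le\rho\le R$. Here $\rho_*$ is the first of these radii for which some element $K'$ meeting $B_{\rho_*}(z)$ has $h_{K'}>\varepsilon_0\rho_*$. If there is none, (5.5) holds for all $\rho\le R$.

By (H2), every element $K$ meeting $B_{\rho_*}(z)$ satisfies $\varepsilon_0\rho_*<\nu h_K+2\mu\rho_*$. Hence $h_K\gtrsim\rho_*$. A point of $K\cap B_{\rho_*/2}(z)$ therefore lies in a homothetic copy of $K$ that is contained in $K\cap B_{\rho_*}(z)$ and has diameter comparable to $\rho_*$. An inverse estimate on this copy gives $|\nabla U|\lesssim\tilde e(\rho_*)/\rho_*$ on $B_{\rho_*/2}(z)$.

Thus (5.5) holds for all $\rho\le R$ and all $z$. Theorem A.2 completes the proof. ∎

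**Theorem 5.1 (A discrete De Giorgi estimate).** *Let $r>d$, $0<\alpha<\alpha_0$ and $\alpha\le1-d/r$. Let $A:\Omega\to\mathbb M$ be measurable, and let $\mathcal T$ and $V$ be as above, with any degree $p\ge1$. If $u_h\in V$ satisfies*

$$(A\nabla u_h+F,\nabla v)=0\qquad\forall v\in V,\tag{5.6}$$

*then $\|u_h\|_{C^\alpha(\overline\Omega)}\lesssim\|F\|_{L^r(\Omega)}$.*

*Proof.* Testing with $u_h$ gives $\|\nabla u_h\|_\Omega\lesssim\|F\|_{L^r}$. Apply Lemma 5.3 with $q=0$ and $R=\operatorname{diam}\Omega$, and recall that $u_h=0$ on $\partial\Omega$. ∎

### 5.3 The main estimate

**Theorem 5.2 (A discrete De Giorgi–Nash estimate).** *Let $p\ge1$ and $q\ge0$, and let $\alpha$ satisfy (2.4). Assume (H1)–(H4) with $\mu\le\mu_0$, and let $u_h$ solve (3.1). Then, for $t\in I_n$, for $t'\in I_m$ with $m\le n$, and for $|x-y|\le\sqrt{t_n}$,*

$$|u_h(x,t)-u_0(x)|\lesssim M_n,\tag{5.7}$$

$$|u_h(x,t)-u_h(y,t)|\lesssim M_n\Big(\frac{|x-y|}{\sqrt{t_n}}\Big)^\alpha,\tag{5.8}$$

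$$|u_h(x,t)-u_h(x,t')|\lesssim M_n\Big(\frac{t_n-t_{m-1}}{t_n}\Big)^{\alpha/2}.\tag{5.9}$$

*In particular,*

$$\|u_h\|_{L^\infty(\Omega\times(0,T))}\lesssim\sup|u_0|+\|F\|_{s,r}.\tag{5.10}$$

If $u_0\in C^\alpha(\overline\Omega)$ vanishes on $\partial\Omega$, then $M_n/t_n^{\alpha/2}$ is bounded. The Hölder estimates are then uniform down to $t=0$.

*Proof.* We may assume that the data are not both zero. Put $\delta_n=\Phi_n(\sqrt{k_n})>0$. By (H3) we have $\delta_{n-1}\lesssim\delta_n$. Define the finite numbers

$$Y_n=\sup_{t\in I_n}\sup_x|u(x,t)-u_{n-1}^-(x)|,\qquad Z_n=\sup_{t\in I_n}\ \sup_{0<|x-y|\le\sqrt{k_n}}\frac{|u(x,t)-u(y,t)|}{(|x-y|/\sqrt{k_n})^\alpha}.$$

*Step 1: We show that $Z_n\lesssim\delta_n+Y_n$.* Suppose first that $I_n$ is short, so that $h_K\simeq\sqrt{k_n}$. We compare $u(t)$ with its mean over $I_n$. Spatial inverse estimates, (4.5) and (5.2) give

$$\sqrt{k_n}\,\|\nabla u(t)\|_{L^\infty(K)}\lesssim k_n^{-d/4}\|g\|_{K\times I_n}\lesssim\delta_n.$$

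Hence $Z_n\lesssim\delta_n$.

If $I_n$ is not short, take the basis from (H4), normalized by $\int_{I_n}\ell_i^2\,dt=k_n$, and write $u=\sum_i\ell_iU_i$. Testing (3.1) with $\ell_iv/k_n$ gives a system of the form in Lemma 5.3. The terms $E_i$ come from the deviation of $\mathcal A_n$ from the diagonal map, and

$$F_i=\frac1{k_n}\int_{I_n}F\ell_i\,dt,\qquad f_i=-\frac1{k_n}\Big(\int_{I_n}\dot u\,\ell_i\,dt+[u]_{t_{n-1}}\ell_i(t_{n-1})\Big).$$

Since $|\ell_i|\lesssim1$, we have $\|F_i\|_{L^r}\lesssim k_n^{-1/s}\|F\|_{s,r}$. A temporal inverse estimate gives $\|f_i\|_{L^\infty}\lesssim Y_n/k_n$. With $R=\sqrt{k_n}$, these bounds and (5.2) show that $H\lesssim\delta_n+Y_n$. Lemma 5.3 gives the claim.

*Step 2: We show that $Y_n+Z_n\lesssim\delta_n$.* Let $0<\zeta\le\nu^{-1/2}$. We compare the value of $u(t)-u_{n-1}^-$ at $x$ with its mean over $B_{\zeta\sqrt{k_n}}(x)$. By (4.5) and (5.2), this mean is at most $C\zeta^{-d/2}\delta_n$ in absolute value. For $n\ge2$ we have $\zeta\sqrt{k_n}\le\sqrt{k_{n-1}}$, and so

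$$Y_n\lesssim\zeta^{-d/2}\delta_n+\zeta^\alpha(Z_n+Z_{n-1}).$$

For $n=1$ the same holds with $Z_0=0$, because $\omega(\sqrt{k_1})\le\delta_1$.

Let $Z=\max_nZ_n/\delta_n$. Step 1 gives $Z\le C\zeta^{-d/2}+C\zeta^\alpha Z$. A sufficiently small $\zeta$ yields $Z\lesssim1$, and then also $Y_n\lesssim\delta_n$.

*Step 3: Conclusion.* The cylinder $Q_{\sqrt{k_n}}(x,n)$ equals $B_{\sqrt{k_n}}(x)\times I_n$. By Step 2, the oscillation of $u$ on it is at most $C\delta_n$. We compare the means over dyadically growing cylinders by (5.3) and sum the resulting geometric series. This gives

$$|u(x,t)-u_\rho(x,n)|\lesssim\Phi_n(\rho)\qquad\text{for }t\in I_n,\ \sqrt{k_n}\le\rho\le\sqrt{t_n}.\tag{5.11}$$

For $\rho=\sqrt{t_n}$, Lemma 5.1 shows that $|u_\rho(x,n)-u_0(x)|\lesssim M_n$. This proves (5.7) and (5.10).

If $|x-y|\le\sqrt{k_n}$, then (5.8) is the bound on $Z_n$. Otherwise we use (5.11) at $x$ and at $y$ with $\rho=|x-y|$. Both cylinders lie in $Q_{2\rho}(x,n)$, so (5.3) bounds the difference of their means.

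For (5.9), let $\rho^2=t_n-t_{m-1}$, which is at least $\max\{k_m,k_n\}$. If $\rho^2>t_n/2$, we use (5.7) twice. Otherwise $t_m\ge t_n/2\ge\rho^2$, so $\Phi_m\lesssim\Phi_n$ and (5.11) applies at both times. Both cylinders again lie in $Q_{2\rho}(x,n)$, and (5.3) finishes the proof. ∎

**Corollary 5.1 (Fixed quasi-uniform meshes).** *Let the mesh be fixed, shape regular and quasi-uniform, of size $h\le\sqrt T$. Let $A(x,t)\in\mathbb M$ be measurable and integrated exactly. Then (5.10) holds for*

1. *the cG($p$)dG($q$) method with arbitrary time steps of length at most $h^2$;*
2. *the semidiscrete Galerkin method started from the $L^2$-projection of $u_0$;*
3. *the implicit Euler method with any constant time step.*

*Proof.* In the first case, group the steps into slabs of length between $h^2$ and $3h^2$. These slabs are short, and (H1)–(H4) hold with $\mu=0$. For the second case, keep such slabs fixed, take $q=0$, and let the steps tend to zero. The solutions converge uniformly to that of the semidiscrete method, which is a linear system of ordinary differential equations. In the third case, use the first if $k\le h^2$. Otherwise let each step be a slab, and note that $\mathcal A_n$ is diagonal. ∎

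The estimates (5.7)–(5.9) also hold in these three cases, with the slabs used in the proof.

## 6 Convergence analysis

**Theorem 6.1 (Uniform convergence).** *Let $u_0\in C(\overline\Omega)$ vanish on $\partial\Omega$, and let $u$ be the weak solution of (2.2). Consider a sequence of discretizations with exact integration that satisfy (H1)–(H4) with fixed constants and $\mu\le\mu_0$. If $\max_nk_n\to0$, then*

$$\|u-u_h\|_{L^\infty(\Omega\times(0,T))}\to0.$$

*Proof.* By (5.7), $u_h$ is uniformly close to $u_0$ for small times. On any interval $[\tau,T]$ with $\tau>0$, (5.8) and (5.9) give a common modulus of continuity, up to an error that tends to zero with $\max_nk_n$. By the Arzelà–Ascoli argument, every subsequence has a further subsequence that converges uniformly to a continuous $w$ with $w(0)=u_0$. By Lemma 5.1, it also converges weakly in $L^2(0,T;H_0^1(\Omega))$.

We sum Lemma 4.1 as in the derivation of (4.13). The test functions are constant in time on each slab, so the temporal projection in $\mathcal A_n$ can be omitted. The limit therefore satisfies $\dot w=\nabla\cdot(A\nabla w+F)$. By uniqueness, $w=u$. ∎

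## 7 Counterexamples

Throughout this section $d\ge3$ and $\Omega=(-1,1)^d$. In both examples we prescribe an unbounded function and a flux, and then read off the coefficient. For vectors with $\sigma\cdot\xi>0$, put

$$P_\xi=\mathrm{Id}-\frac{\xi\xi^T}{|\xi|^2},\qquad\mathsf A(\xi,\sigma)=P_\xi+\frac{\sigma\sigma^T}{\sigma\cdot\xi}.\tag{7.1}$$

The matrix $\mathsf A(\xi,\sigma)$ is symmetric and positive definite, and it maps $\xi$ to $\sigma$. It is continuous and homogeneous of degree zero in $(\xi,\sigma)$.

**Theorem 7.1 (Shape regularity does not suffice).** *There are a bounded, symmetric, uniformly elliptic $A(x)$, a field $F\in L^\infty(\Omega)^d$, and uniformly shape-regular meshes $\mathcal T_J$ such that the piecewise linear solutions of (5.6) satisfy $\|u_J\|_{L^\infty}\to\infty$.*

*Proof.* Let $\Sigma=\overline\Omega\setminus\frac12\Omega$. Triangulate $\partial\Omega$ and order its vertices. Divide the frustum between each boundary simplex and its half-scale copy by the usual staircase rule. The dyadic dilates of these elements form a conforming mesh $\mathcal T_\infty$ of $\mathbb R^d\setminus\{0\}$.

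For $a\in\mathbb R$, let $X_a$ be the finite-dimensional space of continuous piecewise linear functions on $\mathcal T_\infty$ with $v(2x)=2^av(x)$. We take

$$a=-\tfrac14,\qquad b=2-d-a,$$

so that $b\ne a$ and $b\ne0$. Choose $U\in X_a$ with different values at the two ends of every edge. This excludes only finitely many hyperplanes in $X_a$. The function $U$ is unbounded near the origin, and $\xi=\nabla U$ has a nonzero tangential component on every facet.

The form $\int_\Sigma P_\xi\nabla v\cdot\nabla v'$ is positive definite on $X_b$. To see this, suppose that $P_\xi\nabla v=0$ on $\Sigma$. By scaling, $\nabla v=m_K\xi$ on every element of $\mathcal T_\infty$. Tangential derivatives are continuous across facets, so all $m_K$ are equal. Thus $v=mU+c$, and the homogeneity of $v$ forces $v=0$.

Consequently there is $y\in X_b$ such that $\sigma=\xi+P_\xi\nabla y$ satisfies

$$\int_\Sigma\sigma\cdot\nabla v=0\qquad\forall v\in X_b.$$

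We extend $\sigma$ from $\Sigma$ by $\sigma(2x)=2^{a-1}\sigma(x)$. Since $\sigma\cdot\xi=|\xi|^2>0$, we can set $A=\mathsf A(\xi,\sigma)$. This coefficient takes only finitely many values.

If $\phi$ is a hat function of $\mathcal T_\infty$, then $v=\sum_{j\in\mathbb Z}2^{-jb}\phi(2^j\cdot)$ belongs to $X_b$. A change of variables on each shell gives

$$\int_{\mathbb R^d}A\nabla U\cdot\nabla\phi=\sum_j2^{j(a+d-2)}\int_\Sigma\sigma\cdot\nabla\big(\phi(2^j\cdot)\big)=\int_\Sigma\sigma\cdot\nabla v=0.\tag{7.2}$$

For $J\ge2$ put $\rho=2^{-J}$. Let $\mathcal T_J$ agree with $\mathcal T_\infty$ on $\overline\Omega\setminus\rho\Omega$, and fill $\rho\overline\Omega$ with the cones from the origin over its boundary facets. Only finitely many element shapes occur.

Let $U_J$ be piecewise linear on $\mathcal T_J$, zero at the origin and on $\partial\Omega$, and equal to $U$ at the other nodes. Let $U^\partial$ be piecewise linear, equal to $U$ at the nodes on $\partial\Omega$, and zero at the others. Then $F=A\nabla U^\partial$ is bounded and independent of $J$.

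By (7.2), $(A\nabla U_J+F,\nabla\phi_z)=0$ for every interior node $z\notin\rho\overline\Omega$. For each of the boundedly many nodes in $\rho\overline\Omega$, this quantity is $O(\rho^{a+d-2})$. At those nodes, an inverse estimate and Sobolev's inequality give $|v(z)|\lesssim\rho^{1-d/2}\|\nabla v\|_\Omega$ for every discrete test function $v$. Testing with $v=U_J-u_J$, we find

$$\|\nabla(U_J-u_J)\|_\Omega\lesssim\rho^{a+d/2-1}\le\rho^{1/4}\to0.$$

Hence $u_J\to U$ in $L^2_{\mathrm{loc}}(\frac12\Omega\setminus\{0\})$. Since $U$ is unbounded, no subsequence of $u_J$ is uniformly bounded. ∎

So (H2) cannot be dropped from Theorem 5.1. It cannot be dropped from Theorem 5.2 either. Each $u_J$ is a stationary solution of one implicit Euler step. For it, (5.8) and interpolation with the bounded $L^2$-norm would give a uniform bound.

The second example uses the fact that a higher-order time step is an elliptic system. It adapts De Giorgi's counterexample for systems [23].

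**Theorem 7.2 (Long higher-order steps).** *Let $p,q\ge1$, $T=1$ and $u_0=0$. There are a bounded, symmetric, uniformly elliptic $A(x,t)$ and a bounded $F$ with the following property. For a single time step with exact integration, on quasi-uniform shape-regular meshes, $\|u_h\|_{L^\infty}\to\infty$ as $h\to0$.*

*Proof.* Let $\gamma=5/4$, $b=\gamma/(d-1-\gamma)$ and $z=x/|x|$. For $i=1,2$ put

$$U_i=x_i|x|^{-\gamma},\qquad S_i=|x|^{-\gamma}(e_i+bz_iz).$$

The functions $U_i$ are unbounded and belong to $H^1_{\mathrm{loc}}$, since $2\gamma<d$. Their gradients $\nabla U_i=|x|^{-\gamma}(e_i-\gamma z_iz)$ are linearly independent at every $x\ne0$.

A direct computation gives $\nabla\cdot S_i=0$ away from the origin. This also holds in distributions, since $\gamma<d-1$. Because $0<b\le5/3$,

$$\sum_{i=1}^2S_i\cdot\nabla U_i=|x|^{-2\gamma}\Big(2-\frac{5+b}4(z_1^2+z_2^2)\Big)\ge\tfrac13|x|^{-2\gamma}.\tag{7.3}$$

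Let $\mathcal P$ be the space of polynomials of degree at most $q$ on $(0,1)$, and let $\Pi$ be the $L^2$-projection onto it. Let $\ell$ be the normalized Legendre polynomial of degree $q$. We set

$$U=U_1+\ell U_2,\qquad S=S_1+\ell S_2,\qquad\xi=\nabla U.$$

The vector $\xi$ never vanishes. Fix $x$ with $|x|=1$. By (7.3),

$$\kappa:=\int_0^1S\cdot\xi\,dt\Big/\int_0^1|\xi|^2dt>0.$$

The map $y\mapsto\Pi(P_\xi y)$ is symmetric and positive semidefinite on $\mathcal P^d$. An element of its kernel has the form $y=m(t)\xi$. By the independence of $\nabla U_1$ and $\nabla U_2$, both $m$ and $m\ell$ lie in $\mathcal P$. So $m$ is constant, and the kernel is spanned by $\xi$.

Hence there is a unique $y\in\mathcal P^d$ orthogonal to $\xi$ with $\Pi(P_\xi y)=S-\kappa\xi$, and it depends continuously on $x$. The flux $\sigma=\kappa\xi+P_\xi y$ satisfies

$$\Pi\sigma=S,\qquad\sigma\cdot\xi=\kappa|\xi|^2>0.$$

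Thus $A=\mathsf A(\xi,\sigma)$ is continuous and positive definite on the compact set $\{|x|=1\}\times[0,1]$. We extend it homogeneously of degree zero in $x$. Then $\Pi(A\nabla U)=S$ for all $x\ne0$.

Let $W=\chi U$, where $\chi\in C_c^\infty(\Omega)$ equals one near the origin. Define $D_tW$ by (4.1) with initial value zero. Then $|D_tW|\lesssim|x_1|^{-1/4}$, so integration in $x_1$ gives a bounded $F'$ with $\nabla\cdot F'=D_tW$. The field

$$F=S-\Pi(A\nabla W)+F'$$

is bounded, because its first two terms cancel near the origin.

By construction, $W$ satisfies (3.1) for all $v\in\mathcal P\otimes H_0^1(\Omega)$. The bilinear form is bounded and coercive on this space. Céa's lemma gives $u_h\to W$ in $L^2(0,1;H_0^1(\Omega))$. Since $W$ is unbounded, $\|u_h\|_{L^\infty}\to\infty$. ∎

In this example (H1)–(H3) hold with $\mu=0$. So (H4) cannot be dropped from Theorem 5.2.

## 8 Conclusions

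Standard finite element solutions of parabolic and elliptic equations with measurable coefficients satisfy uniform maximum-norm and Hölder bounds without any discrete maximum principle. The parabolic proof rests on a localized form of the perturbed coercivity of [17, 18], which also accommodates changes of mesh.

The counterexamples show where the scalar theory ends. A strongly graded mesh, or a long higher-order step with a rough time-dependent coefficient, can make the discrete problem behave like a system. Since the decay lemma is proved by compactness, our constants and the threshold $\mu_0$ are not explicit. The threshold plays no role for quasi-uniform discretizations with diagonal or short slabs, where $\mu=0$.

## A Analytic tools

The first theorem combines local boundedness with the interior and boundary Hölder estimates. See [24, Chapter III, §§8 and 10]. Here $Q_\theta=B_\theta(0)\times(-\theta^2,0]$.

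**Theorem A.1 (De Giorgi–Nash).** *There are $\alpha_0\in(0,1]$ and $C$, depending only on $d,\lambda,\Lambda,L$, with the following property. Let $\mathcal O$ be an epigraph, and let $A$ be measurable with values in $\mathbb M$. Suppose that $w\in L^2(-1,0;H^1(B_1))$ vanishes outside $\mathcal O$ and solves $\dot w=\nabla\cdot(A\nabla w)$ weakly in $(\mathcal O\cap B_1)\times(-1,0)$. Then*

$$\operatorname*{ess\,osc}_{Q_\theta}w\le C\theta^{\alpha_0}\|w\|_{Q_1}\qquad\text{for }0<\theta\le\tfrac12.$$

**Theorem A.2 (Morrey's growth theorem [25, Theorem 3.5.2]).** *Let $0<\alpha<1$, and let $U\in H^1(\mathbb R^d)$ be continuous. Suppose that $\rho^{1-d/2}\|\nabla U\|_{B_\rho(z)}\le H(\rho/R)^\alpha$ for all $z$ and all $\rho\le R$. Then $|U(x)-U(y)|\le C(d,\alpha)H(|x-y|/R)^\alpha$ for $|x-y|\le R$.*

The next lemma is a standard variant of the Aubin–Lions lemma.

**Lemma A.1 (A compactness criterion).** *Let $B$ be a ball and $J$ a bounded interval, and let $w_i$ be bounded in $L^2(J;H^1(B))$. Suppose that $(w_i,\psi)$ is precompact in $L^2(J)$ for every $\psi$ in a set with dense span in $L^2(B)$. Then $w_i$ is precompact in $L^2(B\times J)$.*

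*Proof.* By boundedness, the hypothesis extends to all $\psi\in L^2(B)$. Expand $w_i$ in the Neumann eigenfunctions of $B$. Every finite part of the expansion is precompact, and the $H^1$-bound makes the remainders uniformly small. ∎

**Lemma A.2 (Recovering the coefficient).** *If $\sigma\cdot\xi\ge\max\{\lambda|\xi|^2,\Lambda^{-1}|\sigma|^2\}$, then $\sigma=A\xi$ for a matrix $A\in\mathbb M$ that is a Borel function of $(\xi,\sigma)$.*

*Proof.* If $\xi=0$, then $\sigma=0$ and we take $A=\lambda\,\mathrm{Id}$. Otherwise let $a=\sigma\cdot\xi/|\xi|^2\ge\lambda$ and

$$A=a\,\mathrm{Id}+|\xi|^{-2}(\sigma\xi^T-\xi\sigma^T).$$

Then $A\xi=\sigma$ and $A\zeta\cdot\zeta=a|\zeta|^2$. The skew part has norm $|\sigma-a\xi|/|\xi|$. Hence $|A\zeta|^2\le|\sigma|^2|\xi|^{-2}|\zeta|^2\le\Lambda a|\zeta|^2$. ∎

## B Interpolation

The following is a version of the superapproximation property of [19].

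**Lemma B.1 (Superapproximation).** *Let $K$ be a shape-regular simplex, and let $\pi$ be Lagrange interpolation of degree $p\ge1$. Let $v$ be a polynomial of degree at most $p$, and let $\psi\in C^2(K)$. Then $z=\psi v-\pi(\psi v)$ satisfies*

$$h_K^{-1}\|z\|_K+\|\nabla z\|_K\lesssim h_K\big(\|\nabla\psi\|_{L^\infty(K)}\|\nabla v\|_K+\|\nabla^2\psi\|_{L^\infty(K)}\|v\|_K\big).$$

*Proof.* Let $v_K$ and $\psi_K$ be the means over $K$. Since $\pi$ reproduces polynomials of degree at most $p$,

$$z=(1-\pi)\big((\psi-\psi_K)(v-v_K)\big)+v_K(1-\pi)\psi.$$

The product in the first term has Lipschitz constant at most $2h_K\|\nabla\psi\|_{L^\infty}\|\nabla v\|_{L^\infty}$. The standard interpolation estimates therefore give

$$h_K^{-1}|z|+|\nabla z|\lesssim h_K\big(\|\nabla\psi\|_{L^\infty}\|\nabla v\|_{L^\infty}+\|\nabla^2\psi\|_{L^\infty}|v_K|\big).$$

The claim follows from the equivalence of norms for polynomials on $K$. ∎
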